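\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[equation]{Remark}
\newcommand{\Ga}{\Gamma}\newcommand{\ga}{\gamma}\newcommand{\ba}{\backslash}
\newcommand{\e}{\varepsilon}\newcommand{\sd}{\mathsf d}\newcommand{\m}{\mathsf m}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}\newcommand{\cY}{\mathcal Y}\newcommand{\cX}{\mathcal X}
\newcommand{\fr}{\mathfrak r}\newcommand{\fq}{\mathfrak q}\newcommand{\fh}{\mathfrak h}
\newcommand{\fs}{\mathfrak s}\newcommand{\fl}{\mathfrak l}\newcommand{\ft}{\mathfrak t}
\newcommand{\bP}{\mathbb P}\newcommand{\bH}{\mathbb H}\newcommand{\nc}{\mathrm{nc}}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\core}{core}
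\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Fix}{Fix}

\begin{document}

\title[Volume bounds for totally geodesic submanifolds]{Polynomial volume bounds for totally geodesic submanifolds in the convex core}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lee and Oh proved that the convex core of a geometrically finite rank-one manifold of infinite volume contains only finitely many maximal totally geodesic submanifolds of dimension at least two. We show that their total volume, and hence their number, is at most $CV^\kappa$. Here $V$ is the volume of the unit neighborhood of the core, and $C,\kappa$ depend only on the symmetric space. The bound comes from an inequality which needs no geometric finiteness. A linear bound on the total volume is false: for real hyperbolic $n$-manifolds one must have $\kappa\ge 2+1/n$. In finite volume, the same method gives equidistribution at a polynomial rate, with an exponent independent of the manifold.
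\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A rank-one locally symmetric manifold has few totally geodesic submanifolds of finite volume, apart from closed geodesics, unless there is an arithmetic reason for them. Theorems of this kind are usually proved by taking a limit of submanifolds inside one fixed manifold. Such an argument does not tell us how many submanifolds there can be, or how large they can be. The aim of this paper is to bound both quantities, uniformly over all manifolds of infinite volume.

\medskip

Let $X$ be a real, complex, quaternionic or octonionic hyperbolic space, and let $G$ be the identity component of its isometry group. Let $\Ga<G$ be a torsion-free discrete subgroup and $\cM=\Ga\ba X$. All totally geodesic subspaces of $X$ will be complete and of \emph{dimension at least two}. A totally geodesic submanifold $\cN$ of $\cM$ is the image of such a subspace $Y$, and $\vol(\cN)$ means the volume of $\operatorname{Stab}_\Ga(Y)\ba Y$. For a family $\cF$ of distinct such submanifolds, we write
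$$\vol(\cF)=\sum_{\cN\in\cF}\vol(\cN).$$

\subsection*{A polynomial bound}
For $\Ga$ non-elementary, let $V(\cM)$ be the volume of the unit neighborhood of the convex core. Thus $\cM$ is geometrically finite when $V(\cM)<\infty$. If in addition $\vol(\cM)=\infty$, Lee and Oh \cite[Theorems 1.1 and 1.3]{LO} showed that the maximal totally geodesic submanifolds contained in $\core(\cM)$ have finite volume and are finite in number.

\begin{theorem}[Polynomial bound]\label{main}
There exist $C,\kappa>0$, depending only on $X$, with the following property. If $\cM$ is geometrically finite of infinite volume, and $\cF$ is the family of all maximal totally geodesic submanifolds contained in $\core(\cM)$, then
$$\#\cF+\vol(\cF)\le C\,V(\cM)^{\kappa}.$$
\end{theorem}

Cusps and short geodesics are allowed, and there is no restriction on the codimension.

\begin{rmk}
In dimension three, finiteness goes back to McMullen--Mohammadi--Oh \cite{MMO} and Benoist--Oh \cite{BO}. In that dimension Mohammadi and Oh \cite{MO} bounded the number of planes of area at most $T$ in terms of $T$, $V(\cM)$ and an injectivity radius. Their estimate does not bound the areas that occur. Miller \cite{Mi} has recently studied the different question of properly immersed submanifolds which are allowed to leave the core.
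\end{rmk}

\subsection*{Removing geometric finiteness}
Finiteness can fail for geometrically infinite manifolds, as infinite cyclic covers show. The inequality behind Theorem \ref{main} nevertheless holds for every discrete group.

\begin{theorem}\label{general}
There exist $C,\kappa>0$, depending only on $X$, with the following property. Let $\cM=\Ga\ba X$ have infinite volume. Let $\cF$ be a finite family of submanifolds, each maximal among the totally geodesic submanifolds of finite volume. If $\mathcal U$ is the unit neighborhood of their union, then
$$\vol(\cF)\le C\vol(\mathcal U)^\kappa .$$
\end{theorem}

\subsection*{Failure of the linear bound}
Hu and Zhang \cite{HZ} proved that the number of maximal complex totally geodesic submanifolds of a finite-volume non-arithmetic ball quotient is at most linear in its volume. One might therefore hope to take $\kappa=1$ in Theorem \ref{main}. In fact even $\kappa=2$ is too small.

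\begin{theorem}\label{examples}
For every $n\ge3$ there is $c>0$ such that, for every large prime $p$, some geometrically finite real hyperbolic $n$-manifold $\cM_p$ of infinite volume contains a family $\cF_p$ of finite-volume totally geodesic hypersurfaces with
$$V(\cM_p)\le c^{-1}p^n\qquad\text{and}\qquad \vol(\cF_p)\ge c\,p^{2n+1}.$$
In particular, $\kappa\ge2+1/n$ in Theorem \ref{main} for $X=\bH^n_{\mathbb R}$.
\end{theorem}

We do not determine the optimal exponent. Our $\kappa$ comes from a compactness argument and is not computed.

\subsection*{Equidistribution in finite volume}
If $\vol(\cM)<\infty$, distinct maximal submanifolds equidistribute by the theorem of Mozes--Shah \cite{MS}; see \cite[Theorem 1.10]{LO}. We obtain a rate. Let $\mu_{\cF}$ and $\mu_{\cM}$ be the volume measures of $\cF$ and $\cM$, normalized to be probability measures on $\cM$.

\begin{theorem}[Uniform equidistribution]\label{equi}
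There exist $C,c>0$, depending only on $X$, with the following property. Let $\cM$ have finite volume. Let $\cF$ be a finite non-empty family of submanifolds, each maximal among the proper totally geodesic submanifolds of finite volume. Then, for every $1$-Lipschitz $\phi:\cM\to[-1,1]$,
$$|\mu_{\cF}(\phi)-\mu_{\cM}(\phi)|\le C\vol(\cM)^2\vol(\cF)^{-c}.$$
\end{theorem}

\begin{rmk}
Einsiedler--Margulis--Venkatesh \cite{EMV} proved polynomial equidistribution of closed semisimple orbits in congruence quotients, under an assumption on the centralizer. Without arithmeticity, polynomial density of periodic orbits in lattice quotients was proved by Lindenstrauss--Mohammadi \cite{LM} for planes in $3$-manifolds and by Ohm--Sanchez \cite{OS} for real hyperplanes. Both papers deduce bounds for hybrid manifolds. The exponent in \cite{LM} depends on the spectral gap of the manifold.
\end{rmk}

\subsection*{On the proof}
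Let $H$ be the stabilizer of a totally geodesic subspace and $S$ its non-compact simple factor. The lifts of our submanifolds form a discrete subset of $G/H$. The central result, Theorem \ref{dim}, says that this set has large dimension at small scales, unless many of its points lie \emph{exactly} in a small intermediate subspace.

To prove it, we zoom in at a random point and a random scale, along a sequence of counterexamples in which $\Ga$ varies. The limit is an $S$-invariant fractal distribution, essentially in the sense of Hochman \cite{Ho}. A product structure argument, modeled on that of Einsiedler--Katok \cite{EK}, shows that it consists of Lebesgue measures on subspaces. This gives approximate flatness only. Since $\Ga$ is arbitrary, no Diophantine closing lemma is available to make the flatness exact. Instead we magnify the normal directions by the inverse of the error, as in the improvement of flatness for minimal surfaces \cite{Al}, and show that the error is zero. The dynamical input here is that nearby orbits separate along highest weight directions, the phenomenon underlying Ratner's work \cite{Ra}.

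We then pass from large dimension to almost invariance, in the spirit of \cite{Ve, LM}. A commutator identity, valid in every unitary representation, takes the place of the spectral gap. This is why the exponents are uniform. Measure classification enters only through \cite[Theorem 1.1]{LO}, in the deduction of Theorem \ref{main} from Theorem \ref{general}.

\subsection*{Organization}
\begin{itemize}
\item Section \ref{s.pre} collects facts on totally geodesic subspaces and thin parts.
\item Section \ref{s.trans} introduces transverse measures and classifies their scaling limits.
\item Sections \ref{s.flat} and \ref{s.dim} prove exact flatness and the dimension estimate.
\item Section \ref{s.inv} converts dimension into almost invariance.
\item Section \ref{s.proofs} proves Theorems \ref{main}, \ref{general} and \ref{equi}, and Section \ref{s.ex} proves Theorem \ref{examples}.
\end{itemize}

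\section{Totally geodesic subspaces and thin parts}\label{s.pre}
In this section we fix notation and prove two geometric lemmas. Unless stated otherwise, positive constants $c,C$, and those implicit in $\ll$, depend only on $G$. They may change from line to line. Let $K$ be the stabilizer of $o\in X$, let $\sd$ be the distance on $X$, and put $|g|=\sd(o,go)$. We give $\mathfrak g$ the norm defined by the Killing form and the Cartan involution at $o$.

\subsection*{Stabilizers}
We use the structure theory recalled in \cite[Sections 2--3]{LO}. The stabilizer $L_Z$ of a totally geodesic subspace $Z$ is reductive. Its Lie algebra $\fl_Z$ is the sum of a simple algebra $\fl_Z^{\nc}$, generated by the transvections of $Z$, and of its centralizer, which is compact and fixes $Z$ pointwise. Put $\Ga_Z=\Ga\cap L_Z$. By their classification, the totally geodesic subspaces of a rank-one space fall into finitely many congruence classes.

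Fix a proper totally geodesic subspace $Y_0\ni o$, and put $H=L_{Y_0}$. Let $S<H$ be the connected group with Lie algebra $\fs=\fl_{Y_0}^{\nc}$. Fix an Iwasawa decomposition $S=K_SAN_S$, with $K_S=K\cap S$ and $A=\{a_t\}$, and a non-zero $\xi$ in the highest root space of $\fs$. A vector has \emph{weight} $j$ if $a_t$ multiplies it by $e^{jt}$. In any finite-dimensional $S$-module, vectors of positive weight lie in the image of $\xi$.

Write $\mathfrak g=\fh\oplus\fr$, orthogonally for the Killing form, and indicate components by subscripts. The $H$-module $\fr$ has no non-zero $S$-fixed vector. A \emph{submodule} will mean an $S$-submodule, and $B_r$ is the closed ball of radius $r$ about $0$ in $\fr$.

For $Y\in GY_0=G/H$ and a totally geodesic subspace $Z\supset Y$, let $d(Y,Z)$ be the dimension of the orbit of $Y$ under $L_Z$ in $G/H$. We have $d(Y_0,Z)=\dim(\fl_Z\cap\fr)$. The space $\fl_Z\cap\fr=\fl_Z^{\nc}\cap\fr$ determines $T_oZ$, so
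\begin{equation}\label{strict}
d(Y,Y)=0,\qquad d(Y,Z')<d(Y,Z)\quad\text{if }Y\subset Z'\subsetneq Z.
\end{equation}

\begin{lem}\label{integrable}
Let $\fq\subset\fr$ be a submodule with $[\fq,\fq]_\fr\subset\fq$ and $[[\fq,\fq]_\fh,\fq]\subset\fq$. There is a totally geodesic subspace $Z$ such that $\exp(w)Y_0\subset Z$ and $d(\exp(w)Y_0,Z)=\dim\fq$ for all $w\in\fq$.
\end{lem}
\begin{proof}
The sum $\fl$ of $\fq$ and its stabilizer in $\fh$ is a subalgebra containing $\fs$. Its algebraic hull $\fl'$ is reductive, because the normalizer of a non-trivial unipotent subgroup fixes a point at infinity and $S$ does not. The non-compact simple factor of $\fl'$ lies in $[\fl',\fl']\subset\fl$. By \cite[Section 2]{LO} it is invariant under the Cartan involution, so it equals $\fl_Z^{\nc}$ for some $Z\supset Y_0$. The algebras $\fl$, $\fl_Z^{\nc}$ and $\fl_Z$ differ only by $S$-fixed vectors. Hence $\fl_Z\cap\fr=\fq$.
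\end{proof}

\subsection*{Thin parts}
For $p=go$, let $\|\ga\|_p$ be the Hilbert--Schmidt norm of $\Ad(g^{-1}\ga g)-1$, and put
$$\iota(p)=\min\Big(1,\ \inf_{\ga\in\Ga-\{e\}}\|\ga\|_p\Big),\qquad \m=\dim G+1.$$
We also view $\iota$ as a function on $\cM$ and on $\Ga\ba G$. We have $\|\ga\|_{p'}\le e^{C\sd(p,p')}\|\ga\|_p$. Together with a packing argument in $G$, this gives
\begin{equation}\label{iota}
\iota(p')\le e^{C\sd(p,p')}\iota(p),\qquad \#\{\ga\in\Ga:\sd(p',\ga p)\le10\}\ll\iota(p)^{1-\m}.
\end{equation}
Let $\Fix(\ga)\subset\partial_\infty X$ be the set of one or two fixed points of $\ga\ne e$. By the Margulis lemma there is $\e_0>0$ such that, for each $p$, all $\ga\in\Ga-\{e\}$ with $\|\ga\|_p<\e_0$ have the same fixed points.

\begin{lem}\label{thick}
Let $Z$ be a totally geodesic subspace with $\dim Z\ge3$, and let $0<\e\le c$. There is a closed connected $\Ga_Z$-invariant set $Z_\e\subset Z$ with
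$$Z\cap\{\iota\ge C\e\}\subset Z_\e\subset\{\iota\ge\e\}.$$
If $\Ga_Z\ba Z_\e$ is compact, then $\Ga_Z\ba Z$ has finite volume.
\end{lem}
\begin{proof}
Along a geodesic, $\|\ga\|_p^2$ is a positive combination of exponentials. So $\{p:\|\ga\|_p<\e\}$ is convex, and it is $\ga$-invariant. Let $U_E(\e)$ be the union of these sets over all $\ga$ with $\Fix(\ga)=E$. Its closure is star-shaped about any point of $E$, hence uniformly quasiconvex. Its closed convex hull $D_E$ therefore lies within bounded distance of it \cite[Section 2.5]{Bo}. Thus the $2$-neighborhood of $D_E$ lies in $U_E(C\e)$. For $C\e\le\e_0$ the latter sets are pairwise disjoint. They accumulate at infinity only on $E$, since the stabilizer of $E$ in $\Ga$ acts freely and properly on $(X\cup\partial_\infty X)-E$.

Whenever $D_E$ meets $Z$, let $W_E$ be the open unit neighborhood of $D_E\cap Z$ in $Z$. Put $Z_\e=Z-\bigcup W_E$. Radial projection from a point of the convex set $W_E$ identifies $\partial W_E$ with the sphere $\partial_\infty Z$ minus at most two points. As $\dim Z\ge3$, each $\partial W_E$ is connected. The sets $W_E$ are uniformly separated, so $Z_\e$ is connected.

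Suppose that $\Ga_Z\ba Z_\e$ is compact. Then the $W_E$ form finitely many $\Ga_Z$-orbits, and the stabilizer $\Delta$ of $W_E$ is cocompact on $\partial W_E$. If $\Delta$ is trivial, $W_E$ is bounded. Otherwise $\Delta$ fixes a point $\zeta\in E$, which is an ideal point of $W_E$. Then $W_E$, minus at most one geodesic, is covered by the rays from $\partial W_E$ to $\zeta$. The union of the rays from a compact set to $\zeta$ has finite volume, so $\vol(\Delta\ba W_E)<\infty$.
\end{proof}

\section{Transverse measures}\label{s.trans}
In this section and the next three, $\cF$ is a finite non-empty family of finite-volume submanifolds whose lifts lie in $GY_0$. No maximality is assumed. Put $D=\vol(\cF)$, and let $\cS\subset G/H$ be the set of all lifts, which we call \emph{sheets}. The set
$$\cY=\{\Ga g: gY_0\in\cS\}\subset\Ga\ba G$$
is a finite union of closed $H$-orbits. Let $\mu$ be the $H$-invariant measure on $\cY$ which projects to the volume on each member of $\cF$. Its mass is $D$. By \eqref{iota},
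\begin{equation}\label{count}
\#\{Y\in\cS:Y\cap B(p,1)\ne\emptyset\}\ll\iota(p)^{1-\m}D.
\end{equation}
We measure concentration in intermediate subspaces by the numbers
\begin{equation}\label{omega}
\omega_d=\sup_{p,Z}\ \frac{\iota(p)^{\m}}{D}\,\#\{Y\in\cS: Y\subset Z,\ d(Y,Z)\le d,\ Y\cap B(p,1)\neq\emptyset\}.
\end{equation}
Here $0\le d\le\dim\fr$, $p\in X$, and $Z$ runs over all totally geodesic subspaces, including $X$. Note that $0<\omega_d\ll1$, and that $\omega_0\le1/D$ by \eqref{strict}.

\subsection*{Weights}
For $0<\eta\le1$, an \emph{$\eta$-weight} is a Borel function $f:\Ga\ba G\to(0,1]$ with $f(xh)\le e^{\eta|h|}f(x)$ for all $h\in H$. Put $\mu_f=f\mu/\mu(f)$. The next lemma lets us prove power savings by compactness.

\begin{lem}\label{tilt}
Let $\mu_i$ be finite $H$-invariant measures on $\Ga_i\ba G$, let $T_i\to\infty$, and suppose $\mu_i(\cX_i)\ge T_i^{-o(1)}|\mu_i|>0$. There are $\eta_i\to0$ with $\eta_i^2\log T_i\to\infty$, and $\eta_i$-weights $f_i\ge T_i^{-\eta_i^2}$, such that
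$$(\mu_i)_{f_i}\{xh:x\in\cX_i,\ h\in H,\ |h|\le\eta_i\log T_i\}\to1.$$
\end{lem}
\begin{proof}
We may assume $\cX_i$ compact. Let $\eta_i\to0$ so slowly that $T_i^{-\eta_i^2}|\mu_i|=o(\mu_i(\cX_i))$. Put $r_i(x)=\inf\{|h|:xh\in\cX_i\}$ and $f_i=\exp(-\eta_i\min(r_i,\eta_i\log T_i))$.
\end{proof}

\begin{lem}[Non-divergence]\label{nondiv}
Every finite $H$-invariant measure $\mu$ on $\Ga\ba G$ satisfies $\mu\{\iota<\e\}\ll\e^c|\mu|$ for all $\e>0$.
\end{lem}
\begin{proof}
Otherwise Lemma \ref{tilt} applies to a sequence of sets $\cX_i=\{\iota<1/T_i\}$. The weighted measures are asymptotically $S$-invariant, and they give mass $1-o(1)$ to $\{\iota<T_i^{-1/2}\}$. To a point $\Ga_ig$ of this set attach the uniform measure on $g^{-1}\Fix(\ga)$, where $\ga\ne e$ and $\|\ga\|_{go}<\e_0$. For large $i$ this assignment is equivariant under any given compact subset of $S$. Averaging and passing to a limit gives an $S$-invariant probability measure on $\partial_\infty X$. Such a measure would be carried by the two fixed points of each conjugate of $A$ in $S$, which is impossible.
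\end{proof}

Fix a small $r_0>0$ such that $w\mapsto\exp(w)H$ is a chart near $B_{r_0}$. For small $w,w'\in\fr$, define $w'\ominus w\in\fr$ by
$$\exp(-w)\exp(w')H=\exp(w'\ominus w)H.$$
For $x\in\cY$, $b\le r_0$ and a weight $f$, put
$$N(x,b)=\#\{w\in B_b:x\exp w\in\cY\},\qquad \nu_x=\sum_{w\in B_{r_0},\ x\exp w\in\cY}f(x\exp w)\,\delta_w .$$
Near the origin, $\nu_{xh}$ agrees with $h^{-1}\nu_x$ up to a factor $e^{\pm\eta|h|}$. Likewise $\nu_{x\exp w}$ agrees with the image of $\nu_x$ under $w'\mapsto w'\ominus w$ up to a factor $e^{\pm\eta}$.

\begin{lem}[Mass transport]\label{transport}
Let $R\ge1$ and $0<Rb\le c$. For every Borel function $\phi\ge0$ on $\cY$,
$$\int\frac1{\nu_x(B_b)}\int_{B_{Rb}}\phi(x\exp w)\,d\nu_x(w)\,d\mu_f(x)\ll R^{\dim\fr}\int\phi\,d\mu_f.$$
\end{lem}
\begin{proof}
The involution $(x,w)\mapsto(x\exp w,-w)$ commutes with the action $(x,w)h=(xh,h^{-1}w)$ of $H$. It therefore preserves the product of $\mu$ and counting measure, and hence preserves $d\nu_x(w)\,d\mu_f(x)$. So the left side equals
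$$\int\phi(y)\int_{B_{Rb}}\nu_{y\exp w}(B_b)^{-1}\,d\nu_y(w)\,d\mu_f(y).$$
Cover $B_{Rb}$ by $O(R^{\dim\fr})$ balls $B'$ of radius $b/10$. For $w\in B'$ we have $\nu_{y\exp w}(B_b)\gg\nu_y(B')$, so each ball contributes $O(1)$ to the inner integral.
\end{proof}

\subsection*{Scaling limits}
Let $\mathfrak M$ be the space of Radon measures on $\fr$ whose support contains $0$, modulo scalars. Write $\lambda-w$ for the translate of $\lambda$ which moves $w$ to $0$. Call a probability measure $\bP$ on $\mathfrak M$ \emph{admissible} if
\begin{itemize}
\item it is invariant under $S$ and under dilations;
\item for every $\bP$-null set $\cX$ and $\bP$-almost every $\lambda$, we have $\lambda-w\notin\cX$ for $\lambda$-almost every $w$.
\end{itemize}

\begin{prop}\label{lebesgue}
If $\bP$ is admissible, then almost every $\lambda$ is the Lebesgue measure on a submodule of $\fr$.
\end{prop}
\begin{proof}
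Let $\ft(\lambda)$ be the largest linear subspace whose translations preserve $\lambda$ up to scalars. These scalars are given by $e^{\ell}$ for a linear form $\ell$ on $\ft(\lambda)$. By Furstenberg's lemma \cite{Fu}, an $S$-invariant probability measure on a Grassmannian is carried by fixed points. Thus $\ft(\lambda)$, $\ker\ell$ and the span of $\supp\lambda$ are almost surely submodules. As $\fr$ has no trivial subquotient, $\ell=0$.

Choose an invariant complement to $\ft(\lambda)$, as a Borel function of $\ft(\lambda)$. Then $\lambda$ is the product of Lebesgue measure on $\ft(\lambda)$ with a measure on the complement, whose law is again admissible. So we may assume that $\ft(\lambda)=0$ almost surely, and must show that $\lambda=\delta_0$.

Suppose not. Condition on the largest weight $j>0$ occurring in the span of $\supp\lambda$. This preserves admissibility, and we may then assume that $j$ is the largest weight of $\fr$. Write $\fr=V_j\oplus V'$, where $V_j$ has weight $j$ and $V'$ is the sum of the other weight spaces. The map $h_t=e^{-jt}a_t$ preserves $\bP$, fixes $V_j$ and contracts $V'$.

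We claim that almost every $\lambda$ is a product measure on $V_j\times V'$. For $\alpha_1,\alpha_2\in C_c(V_j)$ and $\beta_1,\beta_2\in C_c(V')$, put
$$\Delta(\lambda)=\lambda(B_1)^{-2}\,\big|\det\big(\lambda(\alpha_k\otimes\beta_l)\big)_{k,l}\big|.$$
Fix $\lambda$, and disintegrate its restriction to a large ball as $\int\lambda_z\,d\bar\lambda(z)$ over $z\in V'$. For an ellipsoid $B\subset V'$ centered at $0$, consider the operator
$$\phi\mapsto\bar\lambda(z+B)^{-1}\int_{z+RB}\phi\,d\bar\lambda.$$
By the covering argument of Lemma \ref{transport}, it is bounded on $L^1(\bar\lambda)$ independently of $B$. Consequently the doubling ratios of $\bar\lambda$ for the shrinking ellipsoids $z+h_tB$ are bounded in measure. Moreover, by density of continuous functions, the mean weak-$*$ distance from $\lambda_{z'}$ to $\lambda_z$ over these ellipsoids tends to $0$ in measure. Hence $\Delta(h_t^{-1}(\lambda-w))\to0$ in $\lambda$-measure, for $w\in B_1$.

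Let $\bP'$ be the law of $\lambda-w$, where $w$ is sampled from $\lambda|_{B_1}$. It is absolutely continuous with respect to $\bP$. For $\sigma>0$, the set $\cX=\{\Delta>\sigma,\ d\bP'/d\bP>\sigma\}$ therefore satisfies $\bP(\cX\cap h_t\cX)\to0$. For a flow preserving a probability measure the upper limit is at least $\bP(\cX)^2$, so $\cX$ is null. Thus $\bP'$-almost every measure is a product. Translates of products are products, so the claim follows.

By $S$-invariance, almost surely $u\lambda$ is a product for every $u=\exp(r\xi)$ with $r$ rational. Write $\lambda=\lambda_j\times\lambda'$. Since $u$ fixes $V_j$, the conditional measures of $u\lambda$ are the translates of $\lambda_j$ by $\pr_{V_j}(uz)$, for $z\in\supp\lambda'$. They are all proportional, and $0\in\supp\lambda'$. So $\pr_{V_j}(uz)$ lies in the closed group of translations preserving $\lambda$ up to scalars. By continuity this holds for all real $r$, and by connectedness $\pr_{V_j}(uz)\in\ft(\lambda)=0$. Therefore $\pr_{V_j}\circ\,\xi$ vanishes on the span of $\supp\lambda$. This is impossible, since that span is a submodule containing vectors of weight $j>0$.
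\end{proof}

\section{Exact flatness}\label{s.flat}
In this section we show that if a typical transverse measure is close to a proper submodule, then half of its mass lies exactly in an intermediate subspace. We consider a sequence of groups $\Ga_i$, families $\cF_i$ and $\eta_i$-weights with $\eta_i\to0$. The index $i$ is often omitted. Let $\lambda_{x,b}$ be the image of $\nu_x$ under $w\mapsto w/b$, normalized by $\lambda_{x,b}(B_1)=1$.

\subsection*{Typical points}
Let $V\subset\fr$ be the sum of the highest weight spaces of the irreducible submodules. Let $g_t$ act as $e^{-jt}a_t$ on the irreducible submodules of highest weight $j$. Then $g_t$ preserves every submodule, $a_t^{-1}g_t$ commutes with $S$, and $g_t$ tends to a projection $\pr_V$ onto $V$ as $t\to\infty$. Put
$$E_t=g_tB_1,\qquad E'_t=e^{-t^2}a_tB_1,\qquad \xi_k=\Ad(k)\xi\quad(k\in K_S).$$
Both $\mathbb R\xi$ and $V$ are $AN_S$-invariant. So the $\xi_k$ span $\fs$, and the spaces $k(V\cap\fq)$ span $\fq$ for every submodule $\fq$. By analyticity, if $0\neq n\in\fr$ and $\fq'\subsetneq\fq$ is a linear subspace, then
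\begin{equation}\label{generic}
\xi_kn\ne0\quad\text{and}\quad k(V\cap\fq)\not\subset\fq'\qquad\text{for almost every }k\in K_S.
\end{equation}

There are numbers $\e_t\to0$ with the following property. If $\pi$ lies in the sum of the non-trivial irreducible submodules of $\bigwedge\fr$, then
\begin{equation}\label{shear}
|\xi a_tk\pi|\le\e_t|a_tk\pi|\quad\text{for $k\in K_S$ outside a set of measure }\e_t.
\end{equation}
Indeed, it suffices to treat a unit vector $\pi$ in one irreducible module. The highest weight component of $k\pi$ is a non-zero analytic function of $k$. By compactness, the set where it is small has small measure, uniformly in $\pi$. For the other $k$ and large $t$, the direction of $a_tk\pi$ is close to the highest weight space, which $\xi$ annihilates.

Given $y\in\cY$, $b>0$, $E\in\{E_t,E_t'\}$ and $1\le j\le\dim\fr$, perform the following test. Choose $k\in K_S$ uniformly, and sample $w_1,\dots,w_j$ independently from $\lambda_{y,b}$ restricted to $kE$. Let $\pi$ be $w_1\wedge\dots\wedge w_j$ minus its $S$-fixed component. The test \emph{fails} if $|\xi_k\pi|>\e_t|\pi|$. Let $P_t(y,b)$ be the sum, over $E$ and $j$, of the probabilities of failure.

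\begin{lem}\label{test}
If $t$ is fixed and $b_i\to0$, then $\limsup_i\int P_t(y,b_i)\,d\mu_f(y)\ll\e_t$.
\end{lem}
\begin{proof}
Put $y'=yka_t$ and $w_l=ka_tw_l'$. Up to factors $1+o(1)$, the point $y'$ has law $\mu_f$, and the $w_l'$ are samples from $\lambda_{y',b}$ restricted to $a_t^{-1}E$. The set $a_t^{-1}E$, the weight $f$ and the measure $\mu$ are $K_S$-invariant. Hence so is this law of $(w_l')$, and \eqref{shear} applies.
\end{proof}

\begin{prop}[Exact flatness]\label{flat}
Let $x_i\in\cY_i$ and $b_i\to0$. Suppose that $\lambda_i=\lambda_{x_i,b_i}$ converges to Lebesgue measure on a submodule $\fq$ of dimension $q<\dim\fr$. Suppose also that there are $t_R\to\infty$ such that, for every $R\in\mathbb N$,
\begin{equation}\label{typical}
\limsup_{i\to\infty}\Big(P_{t_R}(x_i,b_i)+\int_{B_R}P_{t_R}(x_i\exp(b_iw),b_i)\,d\lambda_i(w)\Big)\le\frac1R.
\end{equation}
Then, for infinitely many $i$, at least half of $\lambda_i|_{B_1}$ is carried by a $q$-dimensional submodule satisfying the hypothesis of Lemma \ref{integrable}.
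\end{prop}

\begin{proof}
For a submodule $\fq'$, consider the multilinear maps on $\fq'$ with values in $\fr/\fq'$ given by
$$\beta_{\fq'}(w,w')=[w,w']_\fr,\qquad \varrho_{\fq'}(w,w')w''=[[w,w']_\fh,w''].$$
Let $\theta_i\ge0$ be the least number for which some $q$-dimensional submodule $\fq_i$ satisfies
\begin{equation}\label{theta}
b_i\|\beta_{\fq_i}\|+b_i^2\|\varrho_{\fq_i}\|\le\theta_i,\qquad \lambda_i\{w\in B_1:\operatorname{dist}(w,\fq_i)\le\theta_i\}\ge\tfrac12 .
\end{equation}
Then $\theta_i\to0$ and $\fq_i\to\fq$. We assume that $\theta_i>0$ for all large $i$ and contradict minimality.

\medskip\noindent\emph{Step 1: magnifying the normal directions.}
Fix an invariant complement $F$ to $\fq$. Let $J_i:\fq\to\fq_i$ be the projection along $F$, and use the equivariant coordinates
$$w=J_iu+\theta_in,\qquad (u,n)\in\fq\times F.$$
Let $\bar F$ be $F$ together with its sphere of directions at infinity, whose points we represent by unit vectors. Along a subsequence, $\lambda_i$ converges in these coordinates to a measure $\Lambda=\int_\fq\Lambda_u\,du$ on $\fq\times\bar F$. Each $\Lambda_u$ is a probability measure, and $\Lambda(\fq\times F)>0$ by \eqref{theta}.

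We may also assume that $b_i\beta_{\fq_i}/\theta_i\to\beta$ and $b_i^2\varrho_{\fq_i}/\theta_i\to\varrho$, as $F$-valued maps on $\fq$. Both are antisymmetric in the first two variables, and $\beta$ is equivariant. Since $\fh$ is the sum of $\fs$ and its centralizer, $\varrho(u,v)\in\Hom_S(\fq,F)$ for all $u,v$. Take the Jacobi identity modulo $\fh+\fq_i$ and multiply it by $b_i^2/\theta_i$. In the limit we get
\begin{equation}\label{bianchi}
\varrho(u,v)v'+\varrho(v,v')u+\varrho(v',u)v=0.
\end{equation}

We next compute the change of base point. Let $w,w'$ be bounded, with coordinates $(u,n)$ and $(u',n')$, and let $n$ be bounded. We claim that $b^{-1}(bw'\ominus bw)$ has coordinates
\begin{equation}\label{base}
\big(u'-u+o(1),\ \ n'-n+Q(u,u')+o(1+|n'|)\big),
\end{equation}
where
$$Q(u,u')=\tfrac12\beta(u',u)+\tfrac16\varrho(u',u)(2u'-u).$$
The map $(w,w')\mapsto b^{-1}(bw'\ominus bw)$ equals $w'-w+O(b)$ in the $C^1$ norm. It therefore suffices to treat $n=n'=0$.

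In the exponential chart, the vector field on $G/H$ generated by $w\in\fr$ takes at $z$ the value
$$\Big(\pr_\fr\frac{1-e^{-\ad z}}{\ad z}\Big|_\fr\Big)^{-1}\pr_\fr\big(e^{-\ad z}w\big)=\Big(1-\tfrac12\mathsf t_z+\tfrac13\mathsf r_z+\cdots\Big)w.$$
Here $\mathsf t_z=[z,\cdot\,]_\fr$ and $\mathsf r_z=[z,[z,\cdot\,]_\fh]$. The dots stand for a convergent series of words of length at least two in these operators. For bounded $z\in\fq_i$, the operators $\mathsf t_{bz}$ and $\mathsf r_{bz}$ have norm $O(b)$. By \eqref{theta} they preserve $\fq_i$ up to an error $O(\theta)$. So for bounded $z,w\in\fq_i$, the rescaled field of $-bw$ has $F$-component
$$\theta\big(\tfrac12\beta(z,w)+\tfrac13\varrho(z,w)z+o(1)\big).$$
This field equals $-w+O(b)$ in the $C^1$ norm. Integrating along its trajectory $z=u'-su+o(1)$, $0\le s\le1$, gives \eqref{base}.

\medskip\noindent\emph{Step 2: $\Lambda$ lives on the graph of a polynomial.}
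We use the test with $j=q+1$, $E=E_t$ and $t=t_R$. Let $(u_0,n_0)$ be distributed according to $\Lambda$ on $B_R\times F$, and let $k$ be uniform. Sample $(u_l,n_l)$, $1\le l\le q+1$, independently from $\Lambda$ restricted to $(u_0+kE_t)\times\bar F$. Put
$$v_l=u_l-u_0,\qquad m_l=n_l-n_0+Q(u_0,u_l).$$
Almost surely there is a linear relation $\sum c_lv_l=0$, unique up to scale, and all $c_l\ne0$. Let $\varpi$ span $\bigwedge^q\fq$. This vector is $S$-fixed.

By \eqref{base}, the wedge product in the test, divided by $\theta$, tends to a non-zero multiple of $\varpi\wedge\sum c_lm_l$ when all the limits $n_l$ are finite. If only $n_1$ is infinite, we divide by $\theta|n_1|$ instead and obtain a non-zero multiple of $\varpi\wedge n_1$. Letting $i\to\infty$ in \eqref{typical}, we find that outside a set of measure $1/R$,
\begin{equation}\label{relation}
\begin{aligned}
\big|\xi_k\textstyle\sum c_lm_l\big|&\ll\e_t\big|\textstyle\sum c_lm_l\big|&&\text{if all $n_l$ are finite},\\
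|\xi_kn_1|&\ll\e_t&&\text{if only $n_1$ is infinite}.
\end{aligned}
\end{equation}

Write $v_l=kg_tv'_l$, with $v'_l$ uniform in $B_1\cap\fq$. Then $(c_l)$ is the linear relation among the $v_l'$. Put $p_l=\pr_Vv_l'$ and $V_k=k(V\cap\fq)$. Now let $R\to\infty$, keeping $u_0$ in an arbitrary fixed ball. For every Borel set $\cX\subset\bar F$, the translates of $u\mapsto\Lambda_u(\cX)$ vary continuously in $L^1_{\rm loc}$. So the joint law of our variables converges, even if $\bar F$ is given the topology of a disjoint union of $F$ and a sphere. In the limit, given $k,u_0,n_0$ and the $v_l'$, the $n_l$ are independent with laws $\Lambda_{u_0+kp_l}$. Moreover, \eqref{relation} holds almost surely with $\e_t$ replaced by $0$.

By \eqref{generic} and Fubini's theorem, for almost every $k$ the directions in $\ker\xi_k$ carry no $\Lambda$-mass. Also, almost every $u_0$ with $\Lambda_{u_0}(F)>0$ is a density point of such points in $u_0+V_k$. The second line of \eqref{relation} now shows that $\Lambda_{u_0+v}(F)=1$ for almost every such $u_0$ and almost every $v$ in a fixed neighborhood of $0$ in $V_k$. Thus the sets $\{u:\Lambda_u(F)>0\}$ and $\{u:\Lambda_u(F)=1\}$ agree and are $V_k$-invariant, modulo null sets. The $V_k$ span $\fq$, so $\Lambda$ has no mass at infinity.

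Given the $p_l$, the remaining components of the $v'_l$ are independent of the $n_l$. As these components vary, $(c_l)$ has an absolutely continuous law on the projectivized space of relations among the $p_l$. By the first line of \eqref{relation}, the vectors $\xi_km_l$ almost surely satisfy \emph{every} linear relation satisfied by the $p_l$. Fixing samples whose $p_l$ form a basis, we see that
$$\xi_k\big(n-n_0+Q(u_0,u)\big)$$
is almost everywhere a linear function of $u-u_0$ on a fixed neighborhood of $0$ in $V_k$. By \eqref{generic}, $\Lambda_u$ is therefore a Dirac mass at some point $\psi(u)\in F$. Furthermore, for almost every $k$, the function $\xi_k\psi$ is a polynomial of degree at most $2$ on almost every coset of $V_k$.

Put $r=\dim\fr$. Using \eqref{generic}, choose such elements $k_1,\dots,k_{2r-1}$ successively, so that any $r$ of the $V_{k_l}$ span $\fq$ and any $r$ of the $\xi_{k_l}$ have trivial common kernel. The group ring of $\fq$ acts by translation on measurable functions modulo null sets. Let $\mathfrak J$ be its augmentation ideal, and let $\mathfrak J_l$ be the ideal generated by the difference operators along $V_{k_l}$. For each set $I$ of $r$ indices,
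$$\Big(\prod_{l\in I}\mathfrak J_l^3\Big)\psi=0\qquad\text{and}\qquad\mathfrak J^{3r}\subset\sum_{l\in I}\mathfrak J_l^3.$$
Multiply these inclusions over all $I$. Every resulting term involves at least $r$ distinct indices, so a power of $\mathfrak J$ annihilates $\psi$. By Fr\'echet's theorem, $\psi$ agrees almost everywhere with a polynomial. (The top non-vanishing differences are constants, additive and continuous in each increment. One subtracts a homogeneous polynomial and inducts.)

\medskip\noindent\emph{Step 3: the polynomial is linear and equivariant.}
Let $\mathsf A(u)\in\Hom(\fq,F)$ be the differential of $u'\mapsto\psi(u')+Q(u,u')$ at $u'=u$:
$$\mathsf A(u)v=d\psi_u(v)+\tfrac12\beta(v,u)+\tfrac16\varrho(v,u)u .$$
If $q\geq1$, use the test with $j=q$ and $E=E_t'$. Define $v_l,m_l$ as before, and let $\Phi\in\Hom(\fq,F)$ send $v_l$ to $m_l$. Identify $\Hom(\fq,F)$ with $\bigwedge^{q-1}\fq\otimes F$. Since $\bigwedge^q\fq_i$ is $S$-fixed, $\pi/\theta$ tends to a non-zero multiple of $\Phi$ minus its $S$-fixed component. Thus $|\xi_k\cdot\Phi|\ll\e_t|\Phi|$ outside a set of measure $1/R$. The ellipsoid $E_t'$ has diameter $e^{-t^2+O(t)}$ and eccentricity $e^{O(t)}$, so $\Phi\to\mathsf A(u_0)$ in measure as $t\to\infty$. We conclude that
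$$\mathsf A(u)\in\Hom_S(\fq,F)\quad\text{for all }u\in\fq.$$

Fix $u$ and put $\mathsf B(v)=\partial_v\mathsf A(u)+\frac12\varrho(v,u)\in\Hom_S(\fq,F)$. The symmetry of $d^2\psi$ and \eqref{bianchi} give
$$\mathsf B(v')v-\mathsf B(v)v'=\beta(v,v').$$
Apply $s\in\fs$ to this identity. Since $\beta$ and all $\mathsf B(v)$ are equivariant, we get $\mathsf B(sv)v'=\mathsf B(sv')v$. So the bilinear map $\mathsf E(v,v')=\mathsf B(sv)v'$ is symmetric, and hence equivariant in each variable separately. For $s_1,s_2\in\fs$ it follows that
$$s_1s_2\mathsf E(v,v')=\mathsf E(s_1v,s_2v')=s_2s_1\mathsf E(v,v').$$
As $[\fs,\fs]=\fs$ and $F$ has no fixed vector, $\mathsf E=0$. As $\fs\fq=\fq$, we obtain $\mathsf B=0$, and so $\beta=0$. Now $\partial_{v'}\partial_v\mathsf A=-\frac12\varrho(v,v')$ is both symmetric and antisymmetric, so $\varrho=0$. Therefore $Q=0$ and $\psi(u)=\psi(0)+\mathsf Au$, with $\mathsf A$ constant and equivariant. This conclusion is trivial if $q=0$.

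Finally, use the term $P_{t_R}(x_i,b_i)$ of \eqref{typical}. It gives the first line of \eqref{relation} for the base point $(u_0,n_0)=(0,0)$. There $\sum c_lm_l=(\sum c_l)\psi(0)$, and $\sum c_l\ne0$ almost surely. Letting $R\to\infty$ and using \eqref{generic}, we get $\psi(0)=0$.

\medskip\noindent\emph{Step 4: a better submodule.}
Put $\fq_i'=\{J_iu+\theta_i\mathsf Au:u\in\fq\}$. This submodule is $O(\theta_i)$-close to $\fq_i$. Since $\beta=\varrho=0$,
$$b_i\|\beta_{\fq'_i}\|+b_i^2\|\varrho_{\fq'_i}\|=o(\theta_i).$$
Since $\Lambda$ lives on the graph of $\mathsf A$, all but $o(1)$ of $\lambda_i|_{B_1}$ lies within $\theta_i/2$ of $\fq_i'$. This contradicts the minimality of $\theta_i$.
\end{proof}

\section{Transverse dimension}\label{s.dim}
We now combine the last two sections into an estimate which is uniform in $\Ga$ and $\cF$.

\begin{theorem}\label{dim}
For every $\e>0$ there are $c_\e,T_\e>0$, depending only on $\e$ and $G$, with the following property. If $1\le d\le\dim\fr$, $T\ge T_\e$ and $\omega_{d-1}\le T^{-d-1}$, then
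$$\mu\{x\in\cY: N(x,1/T)>T^{\e-d}D\}\le T^{-c_\e}D.$$
\end{theorem}
\begin{proof}
Otherwise there is a sequence of examples with $T\to\infty$ in which this set has measure at least $T^{-o(1)}D$. Choose weights by Lemma \ref{tilt}. With $\mu_f$-probability tending to $1$,
\begin{equation}\label{heavy}
\nu_x(B_{T^{-1+C\eta}})\ge T^{\e-d-\eta^2}D,\qquad \iota(x)\ge T^{-o(1)}.
\end{equation}
The second inequality follows from Lemma \ref{nondiv} and $\mu_f\le T^{\eta^2}\mu/D$.

Choose $x$ according to $\mu_f$, and independently choose $s$ uniformly in
$$[s_0,s_1]=[\eta\log T,\ (1-C\eta)\log T-1].$$
Put $b=e^{-s}$. By Lemma \ref{transport} with $\phi=1$, the expectations of $\lambda_{x,b}(B_R)$ and of $\lambda_{x,b}(B_{1/R})^{-1}$ are $O(R^{\dim\fr})$. So along a subsequence the law of $\lambda_{x,b}$ converges to a probability measure $\bP$ on $\mathfrak M$.

The limit is $S$-invariant because $\eta\to0$. It is dilation invariant because $s_1-s_0\to\infty$. Since $b\to0$, the rescaled change of base point tends to a translation. Applying Lemma \ref{transport} to bounded continuous functions of $\lambda_{y,b}$ therefore gives the second condition of admissibility. By Proposition \ref{lebesgue}, $\bP$ is carried by Lebesgue measures on submodules.

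We claim that these have dimension at least $d$ almost surely. Suppose that a dimension $q<d$ has probability $p_0>0$. Choose $t_R\to\infty$ so that $\sum_RR^{\dim\fr+1}\e_{t_R}$ is a sufficiently small multiple of $p_0$. By Lemmas \ref{transport} and \ref{test}, Markov's inequality and a diagonal argument, we can choose a subsequence and pairs $(x_i,b_i)$ satisfying both \eqref{heavy} and the hypotheses of Proposition \ref{flat}.

Write $x_i=\Ga_i g_i$. By that proposition and Lemma \ref{integrable}, for infinitely many $i$ there is a subspace $Z$ containing at least $\frac12T^{-d}D$ sheets $Y$ which meet $B(g_io,1)$ and have $d(Y,Z)=q$. Here we used $f\le1$. Thus $\omega_{d-1}\ge T^{-d-o(1)}$, contrary to the hypothesis. This proves the claim.

Put $\ell(s)=\log\nu_x(B_{e^{-s}})$. The difference $\ell(s)-\ell(s+1)$ is non-negative. By the claim it is at least $d-o(1)$ with probability tending to $1$. Hence, for $x$ in a set of $\mu_f$-measure $1-o(1)$,
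$$\ell(s_0)-\ell(s_1+1)\ge\int_{s_0}^{s_1}\big(\ell(s)-\ell(s+1)\big)\,ds\ge(d-o(1))\log T.$$
With \eqref{heavy} this gives $N(x,e^{-s_0})\ge T^{\e-o(1)}D$ at a point where $\iota(x)\ge T^{-o(1)}$. This contradicts \eqref{count}.
\end{proof}

\section{Almost invariance}\label{s.inv}
In this section we show that the sheets inside an intermediate subspace have nearly constant density, provided smaller subspaces contain few sheets.

Let $Z\supsetneq Y_0$ be totally geodesic. Put $L=L_Z$, $d=d(Y_0,Z)$ and $\delta=\omega_{d-1}$. Let $\mu_Z$ be the right $(H\cap L)$-invariant measure on $\{l\in L:lY_0\in\cS\}$ which projects to the volume on each sheet. We use the same symbol for the induced measure on $\Ga_Z\ba L$, which may be infinite. We say that $l\in L$ lies \emph{over} the point $lo\in Z$.

\begin{lem}\label{overlap}
Let $\Omega\subset Z$ be a union of $J$ balls of radius $3$ whose centers satisfy $\iota\ge\sigma$. The part of $\Ga_Z\ba L$ over the image of $\Omega$ has $\mu_Z$-measure at most $(1+CJ^3\sigma^{-2\m}\delta)D$.
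\end{lem}
\begin{proof}
We must bound the volume, modulo $\Ga_Z$, of the set of pairs $(Y,p)$ with $Y\in\cS\cap LY_0$ and $p\in Y\cap\Omega$. Discard the pairs with $Y\subset Z\cap\ga^{-1}Z$ for some $\ga\in\Ga-\Ga_Z$ satisfying $\ga\Omega\cap\Omega\ne\emptyset$. Two remaining pairs which are equivalent under $\Ga$ are equivalent under $\Ga_Z$. So the remaining pairs contribute at most $D$.

By \eqref{iota} there are $O(J^2\sigma^{-\m})$ such elements $\ga$. By \eqref{strict} we have $d(Y,Z\cap\ga^{-1}Z)<d$ for a discarded sheet. Hence each $\ga$ accounts for volume $O(J\sigma^{-\m}\delta D)$.
\end{proof}

Elements of $\fl_Z$ act on functions on $L$ as left-invariant vector fields. We use them to define the norm $\|\cdot\|_{C^2}$.

\begin{prop}\label{invariance}
Let $\phi\in C_c^\infty(L)$ be supported over $B(p,3)$, and let $\zeta\in\fl_Z$ be a unit vector. Then
$$|\mu_Z(\zeta\phi)|\ll\iota(p)^{-\m-1}\,\delta^c\,D\,\|\phi\|_{C^2}.$$
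\end{prop}
\begin{proof}
The left side vanishes for $\zeta\in\fh\cap\fl_Z$. The rest of $\fl_Z$ is spanned by $K_S$-conjugates of highest weight vectors of positive weight. Replacing $\xi$ by some $\xi_k$, we may thus assume that
$$[\xi,\zeta]=0,\qquad \zeta=[\xi,\zeta']\quad\text{with }\zeta'\in\fl_Z,\ |\zeta'|\ll1.$$
Normalize $\phi$ by $\iota(p)^{-\m}\|\phi\|_{C^2}=1$, and let $\Phi$ be its sum over $\Ga_Z$. By \eqref{iota}, $\Phi$ and its derivatives of order at most two are $O(1)$, both uniformly and in $L^2(\Ga_Z\ba L)$ for Haar measure.

Put $\tau=\delta^{-c_1}$ and $T=\tau^{C_1}$. We will choose $C_1$ large, and then $c_1$ small. By \eqref{count}, $|\mu_Z(\zeta\phi)|\ll D$. We may therefore assume that $\tau$ is large and $\iota(p)\ge1/\tau$.

Let $u_r=\exp(r\xi)$ act by right translation. Since $\Ad(u_{-r})\zeta'=\zeta'-r\zeta$, we have
$$r\,u_r\zeta\Phi=u_r\zeta'\Phi-\zeta'u_r\Phi .$$
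Pairing with $\zeta\Phi$ and integrating by parts gives $|\langle u_r\zeta\Phi,\zeta\Phi\rangle|\ll(1+|r|)^{-1}$. So the function
$$\Psi=\frac1\tau\int_0^\tau u_r\zeta\Phi\,dr$$
satisfies $\|\Psi\|_2^2\ll\tau^{-1/2}$. It is bounded and $\tau^C$-Lipschitz. It is supported over the image of $B(p,C\log\tau)$, where $\iota\ge\tau^{-C}$. By invariance, $\mu_Z(\zeta\phi)=\mu_Z(\Psi)$.

Let $\cX\subset\cY$ be the exceptional set of Theorem \ref{dim} for $\e=1/(8C_1)$. For small $c_1$ that theorem applies. Call a point of $\supp\mu_Z$ \emph{bad} if its image in $\cY$ lies in $\cX$, and \emph{good} otherwise. We split $\int|\Psi|\,d\mu_Z$ into three parts.

First, for small $c_1$, Lemma \ref{overlap} gives $\mu_Z(\supp\Psi)\ll D$. So the set where $|\Psi|\le\tau^{-1/8}$ contributes $O(\tau^{-1/8}D)$.

Second, let $\cX'\subset\cY$ be invariant under the compact centralizer of $S$. Modulo this centralizer, $\mu_Z$ and $\mu$ are locally proportional on each sheet of $LY_0$. By \eqref{iota}, the integral of $|\zeta\Phi|$ over the preimage of $\cX'$ is then $O(\mu(\cX'))$. Taking $\cX'=\cX u_r$, we see that the bad points contribute $O(T^{-c_\e}D)$.

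Third, let $x$ be good with $|\Psi(x)|>\tau^{-1/8}$. For large $C_1$, the ball of radius $c/T$ about $x$ is embedded, and $|\Psi|>\tau^{-1/8}/2$ on it. Its $\mu_Z$-measure is
$$\ll T^{-\dim(H\cap L)}N(x,1/T)\le T^{\e}D\,T^{-\dim L},$$
which is $O(T^\e D)$ times its Haar measure. The set $\{|\Psi|>\tau^{-1/8}/2\}$ has Haar measure $O(\tau^{-1/4})$. Using a maximal $c/T$-separated set of such points $x$, we find that they contribute $O(T^\e\tau^{-1/4}D)=O(\tau^{-1/8}D)$.
\end{proof}

Let $\chi$ be a smooth even function supported in $[-3,3]$. Define the \emph{density} of the sheets at $p\in Z$ by
$$\rho(p)=\frac1D\sum_{Y\in\cS\cap LY_0}\int_Y\chi(\sd(p,p'))\,dp'.$$
Thus $\rho(lo)=D^{-1}\int\phi(l^{-1}x)\,d\mu_Z(x)$, where $\phi(x)=\chi(|x|)$. Differentiating in $l$ applies a right-invariant vector field to $\phi$. Such a field is divergence free, so the result has the form $\sum_j\zeta_j(c_j\phi)$, with smooth coefficients $c_j$ and a basis $\zeta_j$ of $\fl_Z$. Proposition \ref{invariance} gives
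\begin{equation}\label{gradient}
|\nabla\rho(p)|\ll\iota(p)^{-\m-1}\,\omega_{d-1}^{\,c}\,\|\phi\|_{C^2}.
\end{equation}

\section{Volume bounds and equidistribution}\label{s.proofs}
We now deduce the upper bounds of the introduction by induction on $d$.

\begin{prop}\label{induction}
Let $1\le d\le\dim\fr$. Suppose that no sheet $Y$ lies in a totally geodesic subspace $Z$ with $d(Y,Z)=d$ and $\vol(\Ga_Z\ba Z)<\infty$. Then $\omega_d\ll\omega_{d-1}^{\,c}$.
\end{prop}
\begin{proof}
Put $\omega=\omega_d$ and $\delta=\omega_{d-1}$. Suppose that $\delta\le c_2\omega^{C_2}$, where $C_2$ is large and $c_2$ is small. We will reach a contradiction.

Choose $p_0$ and $Z$ attaining at least half the supremum \eqref{omega}. Projecting $p_0$ to $Z$ loses only a constant factor, so assume $p_0\in Z$. By \eqref{count}, $\iota(p_0)\gg\omega$. Most of the sheets counted have $d(Y,Z)=d$, and they lie in boundedly many $L_Z$-orbits. After conjugating $\Ga$, we may assume that the orbit containing the most is $L_ZY_0$. Take $\chi\ge0$ equal to $1$ on $[-2,2]$. Then $\rho(p_0)\gg\omega$.

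As $Z\supsetneq Y_0$, we have $\dim Z\ge3$. Apply Lemma \ref{thick} with $\e=c\,\omega$, so that $p_0\in Z_\e$. By hypothesis the connected set $\Ga_Z\ba Z_\e$ is unbounded. So for any $J$ there are points $p_0,\dots,p_{J-1}\in Z_\e$, each at distance $6$ from an earlier one, whose images in $\Ga_Z\ba Z$ are at mutual distance at least $6$.

Take $J=\lceil C_3\omega^{-\m}\rceil$, with $C_3$ a large constant chosen before $c_2$. By \eqref{gradient},
$$\rho(p_j)\ge\rho(p_0)-CJ\omega^{-\m-1}\delta^c\gg\omega\qquad\text{for all }j.$$
By \eqref{iota}, the part of $\Ga_Z\ba L$ over $B(p_j,3)$ has $\mu_Z$-measure $\gg\omega^{\m}D$. These parts are disjoint, so their total measure is $\gg C_3D$. By Lemma \ref{overlap} it is at most $2D$. This is a contradiction for large $C_3$.
\end{proof}

\subsection*{Infinite volume}
\begin{proof}[Proof of Theorem \ref{general}]
There are finitely many congruence classes of subspaces, so we may assume that all lifts lie in $GY_0$. By maximality and $\vol(\cM)=\infty$, Proposition \ref{induction} applies for every $d$. Since $\omega_0\le1/D$, we obtain $\omega_{\dim\fr}\ll D^{-c}$.

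By Lemma \ref{nondiv}, half of the volume of $\cF$ lies in a set $\{\iota\ge\iota_0\}$, where $\iota_0>0$ depends only on $G$. Balls of radius $1/2$ centered in this set have volume $\gg1$ in $\cM$. So this part of $\cF$ is covered by $O(\vol(\mathcal U))$ unit balls with such centers. Each of them carries volume $O(\omega_{\dim\fr}D)$ of $\cF$. Therefore $1\ll\vol(\mathcal U)D^{-c}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \cite[Theorem 1.1]{LO}, every member of $\cF$ has finite volume. Every finite-volume totally geodesic submanifold lies in the core, so the members of $\cF$ are maximal among those of finite volume. Theorem \ref{general} applies to each finite subfamily, with $\vol(\mathcal U)\le V(\cM)$. This bounds $\vol(\cF)$. Lemma \ref{nondiv} and \eqref{count}, applied to a single submanifold, show that $\vol(\cN)\gg1$. Hence $\#\cF\ll\vol(\cF)$.
\end{proof}

\subsection*{Finite volume}
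\begin{proof}[Proof of Theorem \ref{equi}]
Suppose first that all lifts lie in $GY_0$. We may assume that $D$ is large. Proposition \ref{induction} applies for $d<\dim\fr$, so $\omega_{\dim\fr-1}\ll D^{-c}$.

Take $Z=X$, and let $\chi$ define a radial approximate identity of radius $\sigma$. Then $\rho$ is a probability density on $\cM$, and $|\mu_{\cF}(\phi)-\int\phi\rho|\le\sigma$. Any two points of the connected set $\Ga\ba X_\sigma$ are joined within it by a chain of $O(\sigma^{-\m}\vol(\cM))$ steps of bounded length. By \eqref{gradient}, the oscillation of $\rho$ on this set is $O(\sigma^{-C}\vol(\cM)D^{-c})$. By Lemma \ref{nondiv}, its complement has measure $O(\sigma^c)$, both for $\rho\,d\!\vol$ and for $\mu_{\cM}$. Hence
$$\|\rho-\vol(\cM)^{-1}\|_{L^1(\cM)}\ll\sigma^c+\sigma^{-C}\vol(\cM)^2D^{-c}.$$
Now take $\sigma$ to be a small negative power of $D$, and recall that $\vol(\cM)\gg1$.

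In general, split $\cF$ into boundedly many congruence classes, with volumes $D_j$. Taking $c<1$, we have $\sum_j(D_j/D)D_j^{-c}\ll D^{-c}$, and the theorem follows.
\end{proof}

\section{Examples with superquadratic total volume}\label{s.ex}
We cut a congruence cover along a hypersurface, made embedded as in Millson's construction \cite{Mil}. A second congruence condition produces many hypersurfaces which avoid the cut. In this section constants depend on $n$.

\begin{proof}[Proof of Theorem \ref{examples}]
Realize $\bH^n=\bH^n_{\mathbb R}$ by means of the form $\langle x,y\rangle=-x_0y_0+x_1y_1+\dots+x_ny_n$. Fix a torsion-free subgroup $\Ga_0$ of finite index in the integer points of $\operatorname{SO}(n,1)^\circ$. For an integer vector $v$ with $\langle v,v\rangle>0$, the hyperplane $v^\perp$ has finite volume modulo its stabilizer, by the theorem of Borel and Harish-Chandra. Two distinct hyperplanes $v^\perp$ and $w^\perp$ meet exactly when $\langle v,w\rangle^2<\langle v,v\rangle\langle w,w\rangle$.

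Let $\mathbf e=(0,\dots,0,1)$ and $\Ga_p=\{\ga\in\Ga_0:\ga\mathbf e\equiv\mathbf e\bmod p\}$. By strong approximation, for large $p$ the group $\Ga_0$ is transitive on the quadric $\langle x,x\rangle=1$ over $\mathbb F_p$. Thus $[\Ga_0:\Ga_p]\asymp p^n$.

Inner products of vectors in $\Ga_p\mathbf e$ are congruent to $1$, so they are non-zero integers. Hence the distinct hyperplanes of $\Ga_p\mathbf e^\perp$, which we call walls, are disjoint. Their complement has at most two $\Ga_p$-orbits of components. For a component $\Omega$ with stabilizer $\Ga_\Omega$, the manifold $\Ga_\Omega\ba\bH^n$ has infinite volume, and its core lies in $\Ga_\Omega\ba\overline\Omega$. The latter has volume $O(p^n)$. Its boundary is totally geodesic of volume $O(1)$, since $\Ga_p$ contains the stabilizer of $\mathbf e$ in $\Ga_0$. Therefore $V(\Ga_\Omega\ba\bH^n)\ll p^n$.

Let $\mathcal V$ be the $\Ga_p$-invariant set of primitive integer vectors $v$ with
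$$0<\langle v,v\rangle<p^2/9,\qquad \langle v,\mathbf e\rangle\in[p/3,2p/3]+p\mathbb Z .$$
For $v\in\mathcal V$ and $\ga\in\Ga_p$ we have $|\langle v,\ga\mathbf e\rangle|\ge p/3$. So $v^\perp$ meets no wall.

Fix a ball $B\subset\bH^n$ which injects into $\Ga_0\ba\bH^n$. Consider the real vectors $v$ for which $0<\langle v,v\rangle<1/9$ and $v^\perp$ meets the concentric ball of half the radius. They contain an open box. The dilate of this box by $p$ contains $\gg p^{n+1}$ primitive integer vectors $v$ with $\langle v,v\rangle\not\equiv0\bmod p$.

For each such $v$, every level set of $\langle v,\cdot\rangle$ on the quadric has $p^{n-1}+O(p^{n/2})$ points. As $n\ge3$, we get $\ga v\in\mathcal V$ for $\gg p^n$ cosets $\Ga_p\ga\subset\Ga_0$. The balls $\ga B$ for distinct cosets have disjoint images in $\Ga_p\ba\bH^n$. So the hyperplanes $v^\perp$, $v\in\mathcal V$, have total volume $\gg p^{2n+1}$ modulo $\Ga_p$.

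Each of these hyperplanes lies in one component, which its stabilizer preserves. Hence for some $\Omega$, at least half of this volume lies in $\cM_p=\Ga_\Omega\ba\bH^n$. Finite-volume hypersurfaces lie in the core and are automatically maximal, so the lower bound on $\kappa$ follows.
\end{proof}

\begin{thebibliography}{MMO}
\bibitem[Al]{Al} W. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).
\bibitem[BO]{BO} Y. Benoist and H. Oh, \emph{Geodesic planes in geometrically finite acylindrical $3$-manifolds}, Ergodic Theory Dynam. Systems 42 (2022).
\bibitem[Bo]{Bo} B. Bowditch, \emph{Geometrical finiteness with variable negative curvature}, Duke Math. J. 77 (1995).
\bibitem[EK]{EK} M. Einsiedler and A. Katok, \emph{Invariant measures on $G/\Gamma$ for split simple Lie groups}, Comm. Pure Appl. Math. 56 (2003).
\bibitem[EMV]{EMV} M. Einsiedler, G. Margulis and A. Venkatesh, \emph{Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces}, Invent. Math. 177 (2009).
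\bibitem[Fu]{Fu} H. Furstenberg, \emph{A note on Borel's density theorem}, Proc. Amer. Math. Soc. 55 (1976).
\bibitem[Ho]{Ho} M. Hochman, \emph{Dynamics on fractals and fractal distributions}, arXiv:1008.3731.
\bibitem[HZ]{HZ} T. Hu and R. Zhang, \emph{Quantitative finiteness for maximal complex totally geodesic submanifolds of non-arithmetic ball quotients}, arXiv:2611.03514.
\bibitem[LO]{LO} M. Lee and H. Oh, \emph{Properness and finiteness of totally geodesic submanifolds in the convex core}, arXiv:2511.09377.
\bibitem[LM]{LM} E. Lindenstrauss and A. Mohammadi, \emph{Polynomial effective density in quotients of $\mathbb H^3$ and $\mathbb H^2\times\mathbb H^2$}, arXiv:2112.14562.
\bibitem[MMO]{MMO} C. McMullen, A. Mohammadi and H. Oh, \emph{Geodesic planes in hyperbolic $3$-manifolds}, Invent. Math. 209 (2017).
\bibitem[Mi]{Mi} N. Miller, \emph{Arithmeticity, superrigidity, and totally geodesic submanifolds of infinite-volume hyperbolic manifolds}, arXiv:2610.23594.
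\bibitem[Mil]{Mil} J. Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. 104 (1976).
\bibitem[MO]{MO} A. Mohammadi and H. Oh, \emph{Isolations of geodesic planes in the frame bundle of a hyperbolic $3$-manifold}, arXiv:2002.06579.
\bibitem[MS]{MS} S. Mozes and N. Shah, \emph{On the space of ergodic invariant measures of unipotent flows}, Ergodic Theory Dynam. Systems 15 (1995).
\bibitem[OS]{OS} K. W. Ohm and A. Sanchez, \emph{Quantitative finiteness of hyperplanes in hybrid manifolds}, arXiv:2506.14478.
\bibitem[Ra]{Ra} M. Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of Math. 134 (1991).
\bibitem[Ve]{Ve} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. 172 (2010).
\end{thebibliography}

\end{document}
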